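\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\VV}{\mathbb V}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\PPP}{\mathcal P}
\newcommand{\HH}{\mathrm H}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

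\title{The Mumford--Tate conjecture in Kummer towers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a curve $X$ over a number field and rational functions $f_1,\ldots,f_r$ on it, we prove the Mumford--Tate conjecture for the new parts of the Jacobians of all but finitely many of the cyclic covers of $X$ obtained by taking a root of a monomial in the $f_i$. No genericity assumption is made on the curve, the functions or the exponents. In particular, for every finite $S\subset\PP^1(\Qb)$ there is an integer $d_0$ such that the conjecture holds for the Jacobian of every abelian cover of $\PP^1$ which is unramified outside $S$ and has degree prime to $d_0$. The proof compares the divided Frobenius modulo a small prime with multiplicative convolution of perverse sheaves on $\Gm$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a number field $k\subset\Qb\subset\C$ and $\ell$ a prime. Denote by $M$ the Mumford--Tate group of the Hodge structure $\HH^1(A(\C),\Q)$, and by $G_\ell$ the identity component of the Zariski closure of the image of $\Gal(\Qb/k)$ acting on $\HH^1(A_{\Qb},\Q_\ell)$. The Mumford--Tate conjecture predicts that
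$$
G_\ell=M\otimes\Q_\ell .
$$
It depends only on $A_{\Qb}$, and it makes the Hodge and Tate conjectures for the powers of $A$ equivalent to each other.

The conjecture is open in general. It is known for abelian varieties with complex multiplication \cite{Poh68}, for those with endomorphism ring $\Z$ and dimension outside a sparse set \cite{Pin98}, and for a list of types of Shimura data \cite[Theorem 1.3.4]{Vas08}, and it is stable under products \cite{Com19}. The results of Pink and Vasiu exclude proper subgroups of $M$ by looking at their Hodge cocharacters, so for unitary groups they depend on the signatures.

Jacobians of cyclic covers are the basic examples of unitary type. For the curves $y^d=f(x)$, with $d$ a prime power and $f$ a polynomial with symmetric or alternating Galois group, J. Xue and Yu. Zarhin computed the Hodge group under some numerical conditions \cite{XZ10}. J. Garnek \cite{Gar24} proved the conjecture when $d$ is an odd prime not dividing $\deg f$, the Galois group of $f$ over $\Q(\mu_d)$ is doubly transitive and a suitable prime divides the discriminant of $f$ exactly once. For arbitrary branch points there is no such arithmetic input, and the signatures may be of no help either. For instance, if $f$ is a rational function with $2n+1$ simple zeros and $2n+1$ simple poles, all signatures are $(2n,2n)$, and this is compatible with a tensor product subgroup $\GL_2\otimes\GL_{2n}$.

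In this article we show that no hypothesis is needed once the degree of the cover is large. Let $X$ be a smooth connected projective curve over $\Qb$, and let $f_1,\ldots,f_r$ be rational functions on $X$ which are multiplicatively independent modulo constants. For $\alpha=(a_1/d,\ldots,a_r/d)\in(\Q/\Z)^r$ of order $d$, consider the smooth projective model of the cover
$$
y^d=f_1^{a_1}\cdots f_r^{a_r},
$$
and let $A_\alpha$ be the \emph{new part} of its Jacobian, that is, the isogeny factor on whose cohomology $\mu_d$ acts through its faithful characters. Our main result, theorem \ref{main}, says that \emph{the Mumford--Tate conjecture holds for $A_\alpha$ for all but finitely many $\alpha$}. For example, given any non-constant $f\in\Qb[x]$, the conjecture holds for the Jacobian of $y^d=f(x)$ for every sufficiently large prime $d$.

The eigenspaces in the cohomology of these covers are twisted de Rham cohomology groups of $X$. We let the exponent which defines the connection and the exponent which defines the Hodge filtration vary separately, so that a single vector space carries a family of filtrations $\Fil_y$ indexed by $y\in\R^r$. Modulo a prime $p$ of size about $(\log d)^2$, Frobenius depends on the exponent in a locally constant way, and multiplies it by $p$. This forces a Tate class to lie in $\Fil^0_y$ not just for one $y$, but for many $y$ along a line. The generic intersection of the $\Fil^0_y$ along a rational line is the Mellin transform of a perverse sheaf on $\Gm$. We show that this sheaf is punctual, and so it only accounts for Hodge classes.

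Several of the ingredients have earlier sources. Frobenius-stable subspaces of the Hodge filtration are used to bound algebraic classes in \cite{CS20}. The continuity of Frobenius in the exponents is Dwork's Boyarsky principle \cite{Dwo83}; we use a version modulo $p$ which comes from the construction of Deligne and Illusie \cite{DI87}, applied to covers of the line in \cite{HW13,Pie18}. The relation between convolution groups and Hodge structures in lemma \ref{normalize} is the analogue for $\Gm$ of arguments given for abelian varieties in \cite{LS20,KLM24}.

Section \ref{review} collects the facts about Mumford--Tate groups and convolution that we need, and section \ref{twisted} sets up the twisted cohomology groups and their Frobenius. The two halves of the comparison are carried out in sections \ref{tate} and \ref{hodge}. The last section contains the main theorem and its consequences.

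\section{Review of Mumford--Tate groups and convolution}\label{review}

Let $A$ be an abelian variety over $\Qb$, and $M$, $G_\ell$ as above. We will use the following results.

\begin{thm}\label{known}
\begin{enumerate}
\item $G_\ell\subseteq M\otimes\Q_\ell$ \cite{Del82}.
\item Both groups are reductive, and the commutant of each of them is given by $\End(A)\otimes\Q_\ell$ \cite{Fal83}.
\item Their centers have the same identity component \cite[Theorem 1.3.1]{Vas08}.
\item If the Mumford--Tate conjecture holds for two abelian varieties, it holds for their product \cite{Com19}.
\end{enumerate}
\end{thm}

A \emph{piece} is an $M$-stable subspace $H$ of $\HH^1(A(\C),\Qb)$ for some $A$, that is, the image of an idempotent of $\End(A)\otimes\Qb$. Finitely many pieces can always be viewed inside a single abelian variety. For an embedding $\lambda:\Qb\to\Qb_\ell$, let $G_\lambda(H)\subseteq M_\lambda(H)$ be the images of $G_\ell$ and $M$ in $\GL(H\otimes_\lambda\Qb_\ell)$. We say that $H$ is \emph{good} if they are equal. By (1), a piece which embeds $M$-equivariantly in a good piece is good. We write $\Ad H$ for the space of endomorphisms of $H$ of trace zero.

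\begin{lem}\label{good}
\begin{enumerate}
\item Being good does not depend on $\ell$ or $\lambda$. In particular it is preserved by the action of $\Gal(\Qb/\Q)$ on the coefficients.
\item $H=H_1\oplus\cdots\oplus H_n$ is good if and only if, after extending scalars by some $\lambda$,
$$
\dim\Hom_{G_\ell}(\Ad H_i,\Ad H_j)\leq\dim\Hom_M(\Ad H_i,\Ad H_j)\quad\text{for all }i,j.
$$
In particular $H$ is good if all $H_i\oplus H_j$ are.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We follow the argument of Serre and Larsen--Pink \cite[Theorem 4.3]{LP95}. Two nested connected reductive groups with the same rank and the same commutant are equal, by a lemma of Zarhin \cite[Lemma 1.1.7]{Vas08}. So it suffices to show that the rank of $G_\lambda(H)$ is independent of $\lambda$. Given two embeddings, choose a number field over which the endomorphisms of $A$ are defined and both monodromy groups are connected. The characteristic polynomial on $H$ of a Frobenius element at a good place has coefficients in $\Qb$ independent of $\lambda$, since Frobenius and the idempotent are both given by endomorphisms of the reduction. By Chebotarev's theorem, the rank is the dimension of the Zariski closure of this set of polynomials.

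(2) The condition is clearly necessary. Suppose that it holds. By theorem \ref{known}(2) the two groups also have the same invariants in each $\Ad H_i$, so they have the same commutant on $\bigoplus_i\End(H_i)$. This space contains the Lie algebras $\mathfrak g\subseteq\mathfrak m$ of $G_\lambda(H)$ and $M_\lambda(H)$. Being the image of a $G_\ell$-equivariant projector, $\mathfrak g$ is stable under $M$, so it is an ideal of $\mathfrak m$. A complementary ideal commutes with $\mathfrak g$, hence with $\mathfrak m$ by theorem \ref{known}(2). It is therefore central, and it vanishes by theorem \ref{known}(3).
\end{proof}

We turn to convolution on $\Gm=\mathrm{Spec}\,\C[t,t^{-1}]$. For $z\in\Q$ let $\LL_z$ be the Kummer sheaf of horizontal sections of $d+z\,dt/t$. Let $\PPP$ be the category of semisimple complex perverse sheaves of geometric origin on $\Gm$ with no constituent $\LL_z[1]$. Its simple objects are the punctual sheaves $\delta_c$ and the middle extensions $j_*\VV[1]$, with $\VV$ irreducible and having non-trivial local monodromy at some point of $\Gm$. Under middle convolution, $\PPP$ is a semisimple Tannakian category with unit $\delta_1$. The objects $N$ for which $1$ is not an eigenvalue of the local monodromy of $N\otimes\LL_z$ at $0$ or $\infty$ form a Tannakian subcategory, on which
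$$
\omega_z(N)=\HH^0(\Gm,N\otimes\LL_z)
$$
is a fibre functor by the K\"unneth formula. See \cite{GL96} and \cite[Chapters 2--4]{Kat12}, where this is written for $\ell$-adic sheaves; the proofs are the same over $\C$. These constructions use only the six operations, so they lift to polarizable Hodge modules \cite{Sai90}, whose coefficients we always extend to $\C$. The K\"unneth and duality isomorphisms then respect the Hodge structures.

Finally we recall the Mellin transform \cite{LS91}. The global sections of the regular holonomic $\mathcal D$-module attached to $N$ form a module over $\C[\mathbf z]$, with $\mathbf z=-t\partial_t$. Its fibre at $z$ is $\omega_z(N)$, and it is free near $z$ if $N$ is in the above subcategory. Its generic fibre $\mathfrak M(N)$ is a vector space over $\C(\mathbf z)$ on which $t$ acts bijectively, and semilinearly for the shift of $\mathbf z$ by $1$. The functor $\mathfrak M$ is a tensor functor, and its K\"unneth and duality isomorphisms specialize to those of $\omega_z$. Every $t$-stable subspace of $\mathfrak M(N)$ is of the form $\mathfrak M(N')$ for a subobject $N'\subseteq N$, as one sees by taking its inverse image in the $\mathcal D$-module.

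\section{Twisted de Rham cohomology and Frobenius}\label{twisted}

A \emph{datum} in $r$ variables is a tuple $\XX=(X,f,\Gamma,e)$ of the following kind. Here $X$ is a smooth connected projective curve over $\Qb$ and $f=(f_1,\ldots,f_r)$ are non-zero rational functions, not all equal to $1$, such that every constant monomial $f^n$ ($n\in\Z^r$) is equal to $1$. Further, $\Gamma$ is a finite group of automorphisms of $X$ which fix the $f_i$, and $e$ is an idempotent of $\Q(\mu_{m_0})[\Gamma]$ for some $m_0$. If $\Gamma$ is trivial and $e=1$ we just write $(X,f)$.

Let $D$ be the set of zeros and poles of the $f_i$ and $U=X-D$. For $P\in D$ put $n_P=(\mathrm{ord}_Pf_i)_i\in\Z^r-\{0\}$. The hyperplanes $n_P\cdot y\in\Z$ in $\R^r$ are the \emph{walls}. A point on no wall is \emph{regular}, and the connected components of the set of regular points are the \emph{chambers}. For regular $y$ the divisor
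$$
D_y=\sum_{P\in D}\lfloor n_P\cdot y\rfloor P
$$
depends only on the chamber of $y$. Since $\sum n_P=0$, we have $\deg D_y<0<\deg(D+D_y)$.

We will deal with finitely many data at a time. We fix a common $m_0$ and a ring $R$, obtained from the integers of a number field $k$ by inverting finitely many primes, over which they all have good reduction: $X$ is smooth and proper, $D$ is a disjoint union of sections, the $f_i$ are units on $U$, $\Gamma$ acts and $e\in R[\Gamma]$. For an $R$-algebra $S$, $s\in S^r$ and a regular $y$, define
$$
C(y,s)=\Bigl[\OO(D_y)\xrightarrow{\ \nabla_s\ }\Omega^1(D+D_y)\Bigr],\qquad\nabla_s=d+\sum_is_i\frac{df_i}{f_i},
$$
and $H(y,s)=e\,\mathbb H^1(X_S,C(y,s))$. By the inequalities on the degrees there is an exact sequence of locally free modules, compatible with base change,
\begin{equation}\label{hodgeseq}
0\to e\,\HH^0(\Omega^1(D+D_y))\to H(y,s)\to e\,\HH^1(\OO(D_y))\to0 .
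\end{equation}
We filter $H(y,s)$ so that the outer terms are $\gr^1$ and $\gr^0$. They do not depend on $s$.

There are two kinds of isomorphisms between these modules. For $u\in\Z^r$, multiplication by $f^u$ gives a filtered \emph{translation} $H(y,s)\cong H(y-u,s-u)$. Next, suppose that $n_P\cdot s-j$ is invertible in $S$ for every $P$ and every integer $j$ between $n_P\cdot y$ and $n_P\cdot y'$. Since $\nabla_s$ acts on a leading term with a pole of order $j$ at $P$ as multiplication by $n_P\cdot s-j$, both $C(y,s)$ and $C(y',s)$ are then quasi-isomorphic to their intersection. This gives a \emph{comparison} isomorphism $H(y,s)\cong H(y',s)$, compatible with translations. It is not filtered, and we denote by $\Fil_{y'}$ the filtration that it induces on $H(y,s)$. In particular, if $\mathbf s$ is a tuple of indeterminates, all the $H(y,\mathbf s)$ over $k(\mathbf s)$ are identified with the single space $H_\eta=e\,\HH^1_{dR}(U,\nabla_{\mathbf s})$, which carries all the filtrations $\Fil_y$.

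Let $s\in\frac1d\Z^r$, and let $\LL_s$ be the local system of horizontal sections of $\nabla_s$ on $U(\C)$. Let $X_d$ be the smooth completion (possibly disconnected) of the $\mu_d^r$-torsor over $U$ defined by the $d$-th roots of the $f_i$. If $s$ is regular, multiplication by $f^s$ identifies $C(s,s)$ with an eigenspace for $\mu_d^r$ in the direct image of the de Rham complex of $X_d$. So $H(s):=H(s,s)$ is the $e$-part of an eigenspace of $\HH^1_{dR}(X_d)$, with its Hodge filtration, and translations are the identity on this eigenspace. We denote by $H_B(s)$ the corresponding piece. It depends only on $s$ modulo $\Z^r$, and its complexification is $e\,\HH^1(U,\LL_s)$.

For $w\in\Z^r$ with $f^w\neq1$ we have a map $f^w:U\to\Gm$. For regular rational $s$ put
$$
K_{w,s}=e\,\mathrm R(f^w)_*\LL_s[1].
$$
Since $\LL_s$ has non-trivial finite monodromy at all points of $D$, this is a semisimple perverse sheaf without punctual constituents, and it underlies a pure Hodge module. We say that $\XX$ is \emph{primitive} if $H_\eta\neq0$ and for every such $w$ there is a finite set $\Sigma\subset\Z^r-\{0\}$ such that $K_{w,s}$ is simple whenever $n\cdot s\notin\Z$ for all $n\in\Sigma$.

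\begin{lem}\label{primitive}
Let $(X,f)$ be a datum. For every sufficiently divisible $m$ there are finitely many primitive data $\XX_j$, with functions $f_1^m,\ldots,f_r^m$ on a finite cover of $X$, such that $H_B(ms)\cong\bigoplus_jH_{j,B}(s)$ whenever both sides are defined.
\end{lem}

\begin{proof}
Let $Y_m$ be the normalization of the image of $(f_1^m,\ldots,f_r^m):U\to\Gm^r$. The direct image of $\C[1]$ under the finite map $U\to Y_m$ is a sum of simple perverse sheaves $\FF_j[1]$. Each of them is cut out by an idempotent $e_j$ from the Galois closure of $U\to Y_m$, with group $\Gamma$, and so defines a datum $\XX_j$. The projection formula gives the decomposition of $H_B(ms)$. The rank of $H_j$ is the Euler characteristic of $\FF_j[1]$, and we discard the $j$ for which it is zero. The number $b(m)$ of remaining ones satisfies $b(m)\leq b(mm')\leq-\chi(U)$, so it is maximal for all sufficiently divisible $m$. We show that the $\XX_j$ are then primitive.

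Write $Y=Y_m$, $\FF=\FF_j$, and rename $f_i^m$ as $f_i$. By Mackey's criterion, $K_{w,s}$ is simple unless there is a component $Z$ of the fibre product $Y\times_{\Gm}Y$ (with respect to $f^w$), other than the diagonal, on a dense open subset of which there is a non-zero map $p_1^*(\FF\otimes\LL_s)\to p_2^*(\FF\otimes\LL_s)$.

If the tuple $p_1^*f/p_2^*f$ is not constant on $Z$, it has a non-zero vector of orders $n$ at some place of $Z$. Comparing local monodromies there, such a map can exist only if $|\Gamma|\,n\cdot s\in\Z$. We put the vectors $|\Gamma|\,n$ in $\Sigma$.

If the tuple is a constant $c$, then $Z$ is the graph of an automorphism $\gamma\neq1$ of $Y$ which lifts translation by $c$, because the $f_i$ generate the function field. Since $\gamma$ preserves $f^w$ it has finite order $m'$, which is also the order of $c$, and $\langle\gamma\rangle$ acts freely. As $\gamma^*\LL_s\cong\LL_s$, a non-zero map gives $\gamma^*\FF\cong\FF$. Then $\FF$ descends to $Y/\langle\gamma\rangle$, and its direct image there is a sum of $m'$ sheaves with the same non-zero Euler characteristic. Since $Y\to Y_{mm'}$ factors through $Y/\langle\gamma\rangle$, we get $b(mm')>b(m)$, a contradiction.
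\end{proof}

Let now $p\equiv1\bmod m_0$ be a large prime, $W=W(\bar{\mathbb F}_p)$ and $E=W[1/p]$. For each such $p$ we fix an embedding $\Qb\to\Qb_p\subset\bar E$, which maps $R$ to $W$. Let $s\in\frac1d\Z^r$ be regular, with $p\nmid d$. Then $ps$ is regular, and $X_d$ has good reduction over $W$ by Abhyankar's lemma. The crystalline Frobenius $\varphi$ commutes with $e\in\Z_p[\Gamma]$, and maps $H(s)_W$ to $H(ps)_W$. By \cite{Maz73} it is strongly divisible: the maps $p^{-i}\varphi$ on $\Fil^i$ induce a $p$-linear bijection
$$
\Phi_s:\gr\bar H(s)\to\bar H(ps)=H(ps,0)_{\bar{\mathbb F}_p},
$$
where the bar denotes reduction modulo $p$.

\begin{lem}\label{locconst}
Let $s,s'\in\Z_{(p)}^r$ lie in the same chamber, so that $\gr\bar H(s)=\gr\bar H(s')$. If the comparison isomorphism between $H(ps,0)$ and $H(ps',0)$ is defined over $\bar{\mathbb F}_p$, it takes $\Phi_s$ to $\Phi_{s'}$.
\end{lem}

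\begin{proof}
Cover the $p$-adic completion of $X_W$ by affine open sets with Frobenius lifts $F_a$ such that $F_a^*D=pD$. Then $F_a^*f_i=f_i^pu_{a,i}$ with $u_{a,i}\equiv1\bmod p$, and $F_a$ lifts to $X_d$ by the rule $f^s\mapsto f^{ps}\prod_iu_{a,i}^{s_i}$. Following \cite[\S2]{DI87}, consider on the logarithmic $1$-forms modulo $p$ the $p$-linear maps $\zeta_a=F_a^*/p$ and $h_{ab}$, where $h_{ab}(dg)=(F_b^*g-F_a^*g)/p$. The crystalline Frobenius is computed on the \v Cech--de Rham complex by the $F_a^*$ and the Taylor homotopies between them, whose terms of order at least $2$ vanish modulo $p^2$. Therefore $\Phi_s$ sends a cocycle $(g_{ab}f^s)$ in $\gr^0$ and a form $\omega f^s$ in $\gr^1$ to the classes of
$$
(g_{ab}^p,\,0)\,f^{ps}\qquad\text{and}\qquad(h_{ab}(\omega),\,\zeta_a(\omega))\,f^{ps}
$$
respectively. Once $f^{ps}$ is removed these formulas do not involve $s$. They define cocycles of the complex $\OO(pD_s)\to\Omega^1(D+pD_s)$, which is contained in both $C(ps,0)$ and $C(ps',0)$.
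\end{proof}

Given finitely many data $\XX_j$ in $r$ variables, we use the union of their walls. A \emph{tensor construction} $T$ is an expression built from the $H_j$ by tensor products, duals, $\Ad$ and Tate twists, with $\Fil^i(T(1))=\Fil^{i+1}T$; we invert in $R$ the ranks of the modules to which $\Ad$ is applied. Strongly divisible lattices are stable under these operations. So we have $T(y,s)$, $T_\eta$, $T_B(s)$ and $\Phi_s:\gr\bar T(s)\to\bar T(ps)$, and lemma \ref{locconst} holds for $T$. For a subspace $V\subseteq\R^r$ and a regular $x$ we set
$$
F_V(x)=F_V(x;T)=\bigcap_{y\in x+V\text{ regular}}\Fil^0_y\,T_\eta .
$$

\section{An upper bound for Tate classes}\label{tate}

In this section we fix finitely many data whose vectors $n_P$ together span $\R^r$. For a tensor construction $T$ and regular $s\in\Z_{(p)}^r/\Z^r$, define subspaces $J_n(s)\subseteq\bar T(s)$ by
$$
J_0(s)=\bar T(s),\qquad J_{n+1}(ps)=\Phi_s\bigl(\text{image of }J_n(s)\cap\Fil^0\text{ in }\gr^0\bar T(s)\bigr).
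$$
This makes sense because multiplication by $p$ is bijective on the set of such $s$. By induction, $J_{n+1}(s)\subseteq J_n(s)$. We will see in lemma \ref{tateclasses} that these spaces contain the reductions of the Tate classes.

A sequence $\beta=\beta_\nu$ in $(\Q/\Z)^r$ is \emph{strict} if, for every non-zero $n\in\Z^r$, we have $n\cdot\beta_\nu\neq0$ for all large $\nu$. Fix such a sequence; we omit $\nu$ from the notation. Let $d$ be the order of $\beta$, choose $Q$ with $(\log d)^2\leq Q\leq(\log d)^3$, and put
$$
\Omega=\{a\beta:a\in(\Z/d)^\times\},\qquad\Pi=\{p\in[Q,2Q]\text{ prime}:p\equiv1\bmod m_0,\ p\nmid d\}.
$$
We represent the elements of $\Omega$ in $[0,1)^r$. They are regular for large $\nu$, and every $p\in\Pi$ permutes them. A property holds for \emph{almost all} $(p,x)\in\Pi\times\Omega$ if the proportion of pairs which satisfy it tends to $1$.

The module $T(x,\mathbf s)$ is a vector bundle on $\mathbb A^r_R$ with generic fibre $T_\eta$, and its fibre at the reduction $\bar x$ of $x$ modulo $p$ is $\bar T(x)$. If a subspace $F\subseteq T_\eta$ extends to a subbundle near $\bar x$, we say that it has \emph{good reduction} at $(p,x)$, and write $\bar F\subseteq\bar T(x)$ for the fibre. Reduction preserves dimensions and inclusions.

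\begin{prop}\label{bound}
After passing to a subsequence, there is a non-zero rational subspace $V\subseteq\R^r$ with the following property. For every tensor construction $T$ and every $\epsilon>0$ there is an $n$ such that, for all large $\nu$ and all pairs $(p,x)\in\Pi\times\Omega$ outside a set of proportion at most $\epsilon$, the space $F_V(x)$ has good reduction at $(p,x)$ and
$$
J_n(x)\subseteq\bar F_V(x).
$$
\end{prop}

The proof uses three lemmas.

\begin{lem}\label{drop}
For every $p\in\Pi$, the proportion of $x\in\Omega$ such that $J_n(x)\not\subseteq\Fil^0\bar T(x)$ is at most $\rk T/(n+1)$.
\end{lem}

\begin{proof}
Call this proportion $c_n$. It is non-increasing in $n$. We have $\dim J_{n+1}(px)\leq\dim J_n(x)$, with strict inequality if $J_n(x)\not\subseteq\Fil^0$. Averaging over $\Omega$ gives $c_0+\cdots+c_n\leq\rk T$.
\end{proof}

\begin{lem}\label{distribution}
\begin{enumerate}
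\item The sets $\Omega$ become equidistributed in $\R^r/\Z^r$.
\item If $\Delta\in\Z[\mathbf s]$ is non-zero, $\Delta(x)$ is a $p$-adic unit for almost all $(p,x)$.
\item There are non-zero vectors $b\in\Z\beta+\Z^r$ with $|b|_\infty\leq d^{-1/(2r)}$ such that the proportion of $x\in\Omega$ with $x+jb\notin\Omega+\Z^r$ tends to $0$, uniformly in $j\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $n\neq0$ the order $q$ of $n\cdot\beta$ tends to infinity, and the mean of $\exp(2\pi i\,n\cdot x)$ over $\Omega$ is $\mu(q)/\phi(q)$. Apply Weyl's criterion.

(2) By (1), $\Delta(x)\neq0$ for almost all $x$. For such $x$, $d^{\deg\Delta}\Delta(x)$ is a non-zero integer of size $d^{O(1)}$, so it has $O(\log d)$ prime factors. On the other hand $|\Pi|\gg(\log d)^2/\log\log d$, by the prime number theorem in arithmetic progressions.

(3) The lattice $\Z\beta+\Z^r$ has covolume $1/d$, so by Minkowski's theorem it contains some $b_0\neq0$ with $|b_0|_\infty\leq d^{-1/r}$. Let $m$ be the product of the primes up to $t=\log d/(2r\log4)$. Then $m\leq4^t=d^{1/(2r)}$, and we take $b=mb_0$. If $x=a\beta$, then $x+jb\equiv(a+mc)\beta$ for an integer $c$ independent of $a$. A prime $q\mid d$ does not divide $a+mc$ if $q\leq t$, and divides it for a proportion at most $1/(q-1)$ of the units $a$ otherwise. Since $d$ has at most $\log d/\log t$ prime factors larger than $t$, the proportion in question is at most $\log d/((t-1)\log t)$, which tends to $0$.
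\end{proof}

\begin{lem}\label{window}
Let $v\in\R^r$ be non-zero, and $V$ the smallest rational subspace which contains it.
\begin{enumerate}
\item For every regular $x$ there are finitely many $\tau_j\in\R$ such that the $x+\tau_jv$ are regular and $F_V(x)=\bigcap_j\Fil^0_{x+\tau_jv}T_\eta$.
\item The function $x\mapsto F_V(x)$ is locally constant outside a closed set of measure zero.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A wall parallel to $v$ is parallel to $V$, so for $y\in x+V$ the line $y+\R v$ lies in no wall. Let $F'(y)$ be the intersection of the spaces $\Fil^0$ attached to the regular points of this line. Finitely many points suffice, so $F'(y')\subseteq F'(y)$ for $y'$ near $y$. Hence the subset of $x+V$ where $\dim F'$ is minimal is open, and $F'$ is locally constant on it. This subset is invariant under $\R v$ and, by the translation isomorphisms, under $V\cap\Z^r$. These two groups generate a dense subgroup of $V$ by Kronecker's theorem, so the subset is all of $x+V$. Thus $F'$ is constant. Since $F'(y)\subseteq\Fil^0_y$ for every regular $y$, we get $F'(x)=F_V(x)$.

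(2) $F_V(x)$ depends only on the set of chambers whose image in $\R^r/V$ contains the image of $x$. The chambers are bounded open polytopes, finite in number modulo $\Z^r$, and $\Z^r$ has discrete image in $\R^r/V$. So their images form a locally finite set of polytopes, and it suffices to stay away from their boundaries and from the walls.
\end{proof}

\begin{proof}[Proof of proposition \ref{bound}]
Let $b$ be as in lemma \ref{distribution}(3). Pass to a subsequence along which $b/|b|_\infty$ tends to a limit $v$, and let $V$ be the smallest rational subspace containing $v$.

By lemma \ref{window} there are finitely many closed boxes $O\subset(0,1)^r$, whose union has measure greater than $1-\epsilon/3$, with the following properties. Each $O$ lies in a chamber, $F_V$ is constant on $O$, and there are finitely many $\tau_j\in\R$ such that $O+\tau_jv$ lies in a chamber $c_j$ and
$$
F_V(x)=\bigcap_j\Fil^0_{c_j}T_\eta\qquad(x\in O).
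$$
There is a dense open subset of $\mathbb A^r_R$ over which, for every box, the comparison isomorphisms between the chamber of $O$ and the $c_j$ are defined and the map $T\to\bigoplus_jT/\Fil^0_{c_j}$ has locally free cokernel. Taking a norm, we find a non-zero $\Delta\in\Z[\mathbf s]$ which vanishes on its complement. If $x\in O$ and $\Delta(x)$ is a $p$-adic unit, then $F_V(x)$ has good reduction and
\begin{equation}\label{reduction}
\bar F_V(x)=\bigcap_j\Fil^0_{c_j}\bar T(x).
\end{equation}

Let $\kappa$ be the total number of the $\tau_j$ for all boxes, and fix $n\geq1$ with $\kappa\rk T/(n+1)<\epsilon/3$. For $p\in\Pi$ let $u_j$ be an integer multiple of $p^nb$ nearest to $\tau_jv$. Since $p^n|b|_\infty\leq(2Q)^nd^{-1/(2r)}\to0$, we have $u_j\to\tau_jv$ uniformly in $p$. So $O+u_j\subset c_j$ for large $\nu$. Given $(p,x)$, let $s\in\Omega$ be such that $p^ns\equiv x\bmod\Z^r$, and put $s_j=s+p^{-n}u_j\in\Z_{(p)}^r$. Consider the conditions
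\begin{enumerate}
\item[(a)] $x$ lies in one of the boxes $O$, and $\Delta(x)$ is a $p$-adic unit;
\item[(b)] $x+u_j\in\Omega+\Z^r$ and $J_n(x+u_j)\subseteq\Fil^0\bar T(x+u_j)$ for all $j$;
\item[(c)] $p^is$ and $p^is_j$ lie in the same chamber for all $j$ and all $0\leq i<n$.
\end{enumerate}
Condition (a) fails for a proportion at most $\epsilon/3+o(1)$ of the pairs, by lemma \ref{distribution}(1,2). The same is true of (b), by lemmas \ref{distribution}(3) and \ref{drop} and the injectivity of $x\mapsto x+u_j$. Condition (c) holds for almost all pairs, because $p^is$ runs through $\Omega$ modulo $\Z^r$ when $x$ does, $\Omega$ is equidistributed, and $p^i(s_j-s)=O(1/Q)$.

Suppose that the three conditions hold. By (c), lemma \ref{locconst} and induction, $J_i(p^is)=J_i(p^is_j)$ for $1\leq i<n$. Translation by $p^ns-x$ identifies $\bar T(p^ns)$ with $T(x,\bar x)$ and $\bar T(p^ns_j)$ with $T(x+u_j,\bar x)$, and the comparison isomorphism between these is defined by (a). By lemma \ref{locconst} again, it takes $J_n(x)$ to $J_n(x+u_j)$. So (b) says that $J_n(x)\subseteq\Fil^0_{c_j}\bar T(x)$ for all $j$ attached to $O$, and we conclude by \eqref{reduction}.
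\end{proof}

It remains to relate $J_n$ to Galois invariants. We write $T_B(x)^{G_p}$ for the invariants of $G_p$ in $T_B(x)\otimes\Qb_p$, formed with the embedding that we fixed for $p$.

\begin{lem}\label{tateclasses}
For $p\in\Pi$ there are subspaces $L(x)\subseteq\Fil^0\bar T(x)$, $x\in\Omega$, such that $\Phi_x$ maps the image of $L(x)$ in $\gr^0$ onto $L(px)$ and $\dim L(x)\geq\dim T_B(x)^{G_p}$. In particular $L(x)\subseteq J_n(x)$ for all $n$.
\end{lem}

\begin{proof}
The $p$-adic realization $\mathcal V$ of $T_B(x)$, with coefficients in $\Q_p(\mu_d)$, is a representation of $\Gal(\bar E/E)$. By the comparison theorem for abelian varieties with good reduction \cite{Fon82} it is crystalline, and its filtered $\varphi$-module is $\bigoplus_iT(p^ix)_E$, where $p^ix$ runs through the orbit of $x$. The subrepresentation $\mathcal V^{G_p}$ is crystalline with finite image. It is therefore unramified, hence trivial. Its $\varphi$-module is thus a submodule $\bigoplus_iL_i$ of slope $0$, contained in $\Fil^0$, and each $L_i$ has dimension $\dim T_B(x)^{G_p}$. The other points of the orbit give the same representation over $\Q_p$ and the same $L_i$.

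By strong divisibility, $\varphi$ maps the saturated lattice $L_i\cap T(p^ix)_W$ into $L_{i+1}\cap T(p^{i+1}x)_W$. These maps are bijective, since the slope is $0$. We let $L(p^ix)$ be the reduction of the $i$-th lattice.
\end{proof}

\section{Convolution and Hodge classes}\label{hodge}

We now bound the spaces $F_V(x)$ by Hodge classes. Let $\XX_1,\XX_2$ be primitive data in $r$ variables (possibly equal), $w\in\Z^r$ a vector with $f^w\neq1$ for both of them, and $x$ a regular rational point such that the corresponding objects $K_i=K_{i,w,x}$ are simple. They belong to $\PPP$, since $H_i\neq0$. We call $z\in\Q$ \emph{admissible} if $x+zw$ is regular. This excludes only finitely many classes modulo $\Z$, and $0$ is admissible. For admissible $z$, $\omega_z$ is a fibre functor on the Tannakian category generated by $K_1$ and $K_2$, and $\omega_z(K_i)=H_{i,B}(x+zw)_\C$.

\begin{prop}\label{hodgebound}
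\begin{enumerate}
\item If $T=\Hom(\Ad H_2,\Ad H_1)$, then $\dim F_{\R w}(x;T)\leq\dim T_B(x)^M$.
\item If $h=\rk H_1$ and $K_{1,hw,x}$ is also simple, then $F_{\R w}(x;\Ad H_1)=0$.
\end{enumerate}
\end{prop}

\begin{lem}\label{normalize}
Let $z$ be admissible, $G\subseteq\GL(\omega_zK_1)\times\GL(\omega_zK_2)$ the Tannakian group of $K_1\oplus K_2$, and $\bar G$ its image in the product of the two projective linear groups. Then the image of $M_\C$ in this product is contained in the identity component $\bar G^0$, and every character of $\bar G$ is trivial on $\bar G^0$.
\end{lem}

\begin{proof}
The group $G$ is reductive, so it is the pointwise stabilizer of its invariants in the tensor products of the $\omega_zK_i$ and their duals. Each such space of invariants is $\omega_z$ of the summand supported at $1$ of the corresponding convolution. This summand is a Hodge submodule, by the decomposition by strict support. So $M$ preserves all these spaces, and therefore it normalizes $G$.

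It follows that the image of $\mathrm{Lie}\,M$ in $(\End\,\omega_zK_1\oplus\End\,\omega_zK_2)/\mathrm{Lie}\,G$ is fixed by $G$. By reductivity and Schur's lemma, it lies in the image of the pairs of scalars. Since $M$ is connected, this proves the first claim. By Schur's lemma again, $G$ has no invariants in $\mathrm{Lie}\,\bar G\subseteq\Ad\omega_zK_1\oplus\Ad\omega_zK_2$, nor in its dual. So every character of $\bar G$ has zero differential.
\end{proof}

\begin{lem}\label{twotypes}
Let $N=j_*\VV[1]\in\PPP$ be simple, with $\VV$ a polarizable complex variation of Hodge structure. Let $a\leq b$ be the smallest and largest indices with $\gr^i\VV\neq0$. Then each of $\gr^a\omega_z(N)$ and $\gr^{b+1}\omega_z(N)$ is non-zero for infinitely many $z\in\Q/\Z$.
\end{lem}

\begin{proof}
Let $[m]$ be the $m$-th power map, and $\mathcal E_m$ the quotient $\gr^a$ of the Deligne extension of $[m]^*\VV$ to $\PP^1$ with residues in $[0,1)$. Its parabolic degree is its degree plus the sum of its residue eigenvalues. Let $\delta$ be the parabolic degree of $\mathcal E_1$, and $\sigma\geq0$ the sum of its residue eigenvalues at the points of $\Gm$. The bundle $\mathcal E_1$ is killed by the Higgs field, and the parabolic Higgs bundle attached to $\VV$ is stable of degree $0$ \cite{Sim90}. So $\delta<0$ if $a<b$. If $a=b$, then $\delta=0$ and $\VV$ is unitary with non-trivial local monodromy at some point of $\Gm$, so $\sigma>0$. In both cases $c=\sigma-\delta>0$. Pulling back by $[m]$ multiplies $\delta$ and $\sigma$ by $m$, so $\deg\mathcal E_m\leq-cm$.

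By \cite{Zuc79} we have
$$
\HH^1(\PP^1,\mathcal E_m)=\gr^a\HH^1(\PP^1,j_*[m]^*\VV)=\bigoplus_{z\in\frac1m\Z/\Z}\gr^a\HH^1(\PP^1,j_*(\VV\otimes\LL_z)).
$$
The dimension of the left-hand side tends to infinity with $m$, by Riemann--Roch. The summands on the right have bounded dimension, and are equal to $\gr^a\omega_z(N)$ for all but finitely many $z\in\Q/\Z$. This proves the claim for $\gr^a$. The claim for $\gr^{b+1}$ follows by applying it to the dual of $\VV$ and using Poincar\'e duality.
\end{proof}

\begin{proof}[Proof of proposition \ref{hodgebound}]
Let $T$ be either of the two tensor constructions, and $T(K)\in\PPP$ the result of applying it to $K_1,K_2$. Specialize $\mathbf s$ to $x+\mathbf zw$ over $\C(\mathbf z)$. All comparison isomorphisms remain defined, because $x$ is regular. Let $F$ be the intersection of the $\Fil^0_y$, for regular $y\in x+\R w$, in the specialized space. Finitely many $y$ suffice to define $F$, so $\dim F_{\R w}(x)\leq\dim F$ by semicontinuity.

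The space $e\,\HH^1_{dR}(U,\nabla_{x+\mathbf zw})$ attached to $\XX_i$ is $\mathfrak M(K_i)$, and $t$ acts on it through multiplication by $f^w$, that is, by translation. So $F$ is a subspace of $\mathfrak M(T(K))$, and it is stable under $t$, which takes $\Fil_y$ to $\Fil_{y-w}$. Hence $F=\mathfrak M(N)$ for a direct summand $N$ of $T(K)$. Specializing $\mathbf z$, we get
$$
\omega_z(N)\subseteq\Fil^0\,T(x+zw)_\C\qquad\text{for every admissible }z.
$$

By lemma \ref{normalize}, the Hodge cocharacter acts on $T(x+zw)_\C$ through $\bar G^0$. So it preserves $\omega_z(N)$ and acts trivially on its determinant. Since its weights on $\omega_z(N)$ are non-negative, they are all zero. The same then holds for every subobject of $T(K)$ which is isomorphic to a constituent of $N$. Suppose that $N$ has a non-punctual constituent. A polarizable complex variation of Hodge structure is a direct sum of variations with irreducible monodromy \cite[Proposition 1.13]{Del87}, so this constituent is isomorphic to a Hodge submodule $N'$ of $T(K)$. Then $\omega_z(N')=\gr^0\omega_z(N')$ for all admissible $z$, which contradicts lemma \ref{twotypes}.

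Therefore $N$ is a sum of objects $\delta_c$. Each $\omega_0(\delta_c)$ is a one-dimensional representation of $\bar G$, so $M$ acts trivially on it by lemma \ref{normalize}. Thus $\dim F=\dim\omega_0(N)\leq\dim T_B(x)^M$, which proves (1).

For (2), suppose that $\delta_c$ occurs in $\Ad K_1$. Then $\delta_c*K_1\cong K_1$, and $c\neq1$ by Schur's lemma. Taking determinants gives $c^h=1$. So $K_1$ is isomorphic to its translate by a non-trivial element of $\mu_h$, and $K_{1,hw,x}=[h]_*K_1$ is not simple. Hence $N=0$.
\end{proof}

\section{The Mumford--Tate conjecture for Kummer covers}

Let $X$ be a smooth connected projective curve over $\Qb$, let $f_1,\ldots,f_r\in\Qb(X)^\times$ be multiplicatively independent modulo constants, and let $A_\alpha$ be as in the introduction.

\begin{thm}\label{main}
The Mumford--Tate conjecture holds for $A_\alpha$, at every prime $\ell$, for all but finitely many $\alpha\in(\Q/\Z)^r$.
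\end{thm}

We have to compare two eigenspaces whose exponents may vary at very different speeds, and for this we need one more definition. For a datum $\XX_j$, let $Z_j\subset\Z^r$ be the saturated subgroup of those $n$ with $f^n=1$. It is the orthogonal of the vectors $n_P$. Everything attached to $\XX_j$ depends only on the exponents modulo the span of $Z_j$, so we can view $\XX_j$ as a datum in fewer variables by dividing by $Z_j$, or by a saturated subgroup of it. Under this operation a strict sequence remains strict, and $\Omega$ maps onto the corresponding set with fibres of constant size. We say that $\beta$ is \emph{balanced} if, for every $j$, the ratio of its order $d$ to the order of its image modulo the span of $Z_j$ is bounded. In that case the choice $Q=(\log d)^2$ is allowed for all these quotients, and gives the same set $\Pi$ for large $\nu$. We make this choice.

\begin{prop}\label{pair}
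Let $\XX_1,\XX_2$ be primitive data, $\beta$ a strict balanced sequence and $T=\Hom(\Ad H_2,\Ad H_1)$. After passing to a subsequence,
$$
\dim T_B(x)^{G_p}\leq\dim T_B(x)^M\qquad\text{for almost all }(p,x)\in\Pi\times\Omega.
$$
\end{prop}

\begin{proof}
We may assume that $Z_1\cap Z_2=0$. Let $V$ be given by proposition \ref{bound}, and $L(x)$ by lemma \ref{tateclasses}. Since $L(x)\subseteq J_n(x)$ for all $n$, we have
\begin{equation}\label{LinF}
L(x)\subseteq\bar F_V(x;T)\qquad\text{for almost all }(p,x).
\end{equation}
For any fixed $w$, the simplicity hypotheses of section \ref{hodge} hold for all $x\in\Omega$ once $\nu$ is large, because the data are primitive and $\beta$ is strict.

Suppose first that $V$ is contained in neither $Z_1\otimes\R$ nor $Z_2\otimes\R$. Choose $w\in V\cap\Z^r$ outside $Z_1\cup Z_2$. Then $F_V(x)\subseteq F_{\R w}(x)$, and the result follows from \eqref{LinF} and proposition \ref{hodgebound}(1).

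Otherwise we may assume that $V\subseteq Z_1\otimes\R$, since both dimensions in the statement are symmetric in $\XX_1$ and $\XX_2$. We will show that $L(x)=0$ for almost all $(p,x)$. The filtration $\Fil_y$ on $\Ad H_{1,\eta}$ is constant for $y\in x+V$. On the other hand $V\not\subseteq Z_2\otimes\R$, so $F_V(x;\Ad H_2)=0$ by proposition \ref{hodgebound}(2). Taking orthogonals for the trace form, the spaces $\Fil^1_y\Ad H_{2,\eta}$ with $y\in x+V$ span $\Ad H_{2,\eta}$. An element of $F_V(x;T)$ respects all the filtrations $\Fil_y$, so
$$
F_V(x;T)\subseteq\Hom(\Ad H_{2,\eta},\Fil^1_x\Ad H_{1,\eta}).
$$
Let $I(x)\subseteq\Ad\bar H_1(x)$ be the sum of the images of the elements of $L(x)$. By \eqref{LinF},
\begin{equation}\label{top}
I(x)\subseteq\Fil^1\Ad\bar H_1(x)=\gr^1\Ad\bar H_1(x)
\end{equation}
for almost all $(p,x)$.

Every element of $L(px)$ has the form $\Phi_x\circ\gr(\theta)\circ\Phi_x^{-1}$ with $\theta\in L(x)$. If \eqref{top} holds at $x$, then $\gr(\theta)$ vanishes on $\gr^{-1}$ and $\gr^0$ and maps $\gr^1$ into $I(x)$, so $I(px)\subseteq\Phi_x(I(x))$. Now let $T'=(\Ad H_1)(1)$, for which $\Fil^0T'=\Fil^1\Ad H_1$, and let $J'_n$ be the spaces attached to $T'$. For fixed $n$ and almost all $(p,x)$, \eqref{top} holds at each of the points $p^{-1}x,\ldots,p^{-n}x$ of $\Omega$, and then $I(x)\subseteq J'_n(x)$ by induction.

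Finally apply proposition \ref{bound} to $\XX_1$ alone, divided by $Z_1$. Along a further subsequence it gives a non-zero rational subspace $V'$ of the quotient, and $F_{V'}(x;T')\subseteq F_{V'}(x;\Ad H_1)=0$ by proposition \ref{hodgebound}(2). So for every $\epsilon>0$ there is an $n$ such that $J'_n(x)=0$ outside a proportion $\epsilon$ of the pairs, for large $\nu$. Hence $I(x)=0$, that is $L(x)=0$, for almost all $(p,x)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $H[\alpha]$ be the eigenspace in $\HH^1(A_\alpha(\C),\Qb)$ whose complexification is $\HH^1(X,j_*\LL_\alpha)$. The cohomology of $A_\alpha$ is the sum of the pieces $H[a\alpha]$, for $a$ a unit modulo the order of $\alpha$. If the theorem is false, lemma \ref{good} gives a sequence of pairs $(\alpha_1,\alpha_2)$, where $\alpha_1$ and $\alpha_2$ have the same order and this order tends to infinity, such that $H[\alpha_1]\oplus H[\alpha_2]$ is not good.

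Among the torsion translates of subtori of $(\R/\Z)^{2r}$ which contain infinitely many of these pairs, choose one of minimal dimension $q\geq1$. Passing to a subsequence, we can write
$$
\alpha_i=\zeta_i+\iota_i(\beta)\qquad(i=1,2),
$$
where the $\zeta_i\in(\Q/\Z)^r$ are fixed, $(\iota_1,\iota_2)$ is a fixed embedding of $(\R/\Z)^q$ given by integer matrices, and $\beta$ is a sequence in $(\Q/\Z)^q$. This sequence is strict, by the minimality of $q$. The orders of $\beta$, $\iota_i(\beta)$ and $\alpha_i$ agree up to bounded factors. In particular $\iota_i\neq0$.

Let $X'\to X$ be a connected finite cover on which $\LL_{\zeta_1}$ and $\LL_{\zeta_2}$ become trivial, and let $f^{(i)}$ be the $q$-tuple of monomials in $f$ given by the columns of $\iota_i$. Since $f_1,\ldots,f_r$ are independent modulo constants, $(X',f^{(i)})$ is a datum in $q$ variables, whose subgroup $Z$ is the kernel of $\iota_i$ on $\Z^q$. So $\beta$ is balanced. Denote the pieces of this datum by $H^{(i)}_B$. For large $\nu$ the point $\beta$ is regular, and pull-back embeds $H[\alpha_i]$ in $H_B^{(i)}(\beta)$, compatibly with the Hodge structures. Thus $H^{(1)}_B(\beta)\oplus H^{(2)}_B(\beta)$ is not good. By lemma \ref{good}(1), neither is its Galois conjugate $H^{(1)}_B(a\beta)\oplus H^{(2)}_B(a\beta)$, for any $a$ prime to the order of $\beta$.

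Apply lemma \ref{primitive} to both data with the same $m$, and choose $\beta'$ with $m\beta'=\beta$. We get finitely many primitive data $\XX_j$ for which $\beta'$ is strict and balanced. For large $\nu$ and every $x=a\beta'$ in the set $\Omega$ attached to $\beta'$, we have
$$
H^{(1)}_B(a\beta)\oplus H^{(2)}_B(a\beta)\cong\bigoplus_jH_{j,B}(x).
$$
Apply proposition \ref{pair} in turn to all ordered pairs of the $\XX_j$, including the pairs of equal data. For large $\nu$ in a subsequence, there is some $(p,x)$ at which all the resulting inequalities hold. By lemma \ref{good}(2) the right-hand side is then good, which is a contradiction.
\end{proof}

\begin{cor}\label{tower}
There is an integer $d_0\geq1$ with the following property. Let $Y\to X$ be a finite cover whose function field is contained in the field generated over $\Qb(X)$ by all roots of $f_1,\ldots,f_r$, and let $Y_0\to X$ be its largest subcover of exponent dividing $d_0$. Then the Mumford--Tate conjecture holds for the Prym variety of $Y\to Y_0$.
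\end{cor}

\begin{proof}
Let $d_0$ kill all the exceptions in theorem \ref{main}. Every character $\chi$ of $\Gal(Y/X)$ is the monodromy of some $\LL_\alpha$, and $\alpha$ is not an exception if $\chi^{d_0}\neq1$. So the Prym variety is an isogeny factor of a product of varieties $A_\alpha$ which satisfy the conjecture, and theorem \ref{known}(4) applies.
\end{proof}

\begin{cor}\label{line}
Let $S\subset\PP^1(\Qb)$ be finite. The Mumford--Tate conjecture holds for all but finitely many isogeny classes of simple factors of Jacobians of abelian covers of $\PP^1$ unramified outside $S$. There is an integer $d_0$, depending only on $S$, such that it holds for the whole Jacobian of every such cover of degree prime to $d_0$.
\end{cor}

\begin{proof}
We may assume that $S=\{\infty,c_1,\ldots,c_r\}$ with $r\geq1$. By Kummer theory these covers are the curves $Y$ of corollary \ref{tower} for $f_i=t-c_i$. There are only finitely many possibilities for $Y_0$, and $Y_0=\PP^1$ if the degree is prime to $d_0$.
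\end{proof}

\begin{rem}
We do not obtain an explicit bound for the exceptional set in theorem \ref{main}. To show that it is always empty is equivalent to the full conjecture, since $A_0$ is the Jacobian of $X$ and every abelian variety is an isogeny factor of a Jacobian.
\end{rem}

\end{document}
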